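\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,microtype}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\E}{\mathbb E}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\sgn}{\operatorname{sgn}}
\numberwithin{equation}{section}
\title{Internal and external bisections of binomial random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For every $p=p(n)$, we prove that the random graph $G_{n,p}$ asymptotically almost surely has a bisection in which every vertex has at least half of its neighbours on the opposite side. If $n(1-p)-\log n\to\infty$, it also has a bisection in which every vertex has at least half of its neighbours on its own side. This proves a conjecture of Anastos, Cooley, Kang and Kwan. We determine the limiting probability of the second property for every $p$. Its threshold is $n(1-p)\sim\log n$ for even $n$ and $n(1-p)\sim\frac12\log n$ for odd $n$. The proof counts a family of bisections together with the set of vertices that violate their inequalities, and removes the violations by selecting from the family. It uses no computer calculation.
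\end{abstract}

\section{Introduction}\label{sec:intro}

Minzer, Sah and Sawhney \cite[Theorem~1.3]{MSS} showed that a random graph of density one half can be bisected so that every vertex has a majority of its neighbours on its own side. We treat this problem and its opposite at every density, and we locate the threshold at which such bisections disappear near the complete graph.

The question goes back to F\"uredi, who conjectured in 1988 that a graph of density one half typically has such a bisection when $o(n)$ exceptional vertices are allowed. Ferber, Kwan, Narayanan, Sah and Sawhney \cite[Theorem~1.1]{FKNSS} proved his conjecture. Dandi, Gamarnik and Zdeborov\'a \cite{DGZ} obtained $o(n)$ exceptions for sparse random graphs of growing average degree, and Anastos, Cooley, Kang and Kwan \cite[Theorem~1.5]{ACKK} did so at bounded average degree. The theorem in \cite{MSS} removes the exceptions at density one half. Both \cite{DGZ} and \cite{MSS} rely on hypotheses checked numerically. Anastos, Cooley, Kang and Kwan \cite[Conjecture~1.2]{ACKK} conjectured that the exceptions can be removed at every density, apart from an obstruction near the complete graph.

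Let $G_{n,p}$ be the graph on $V=[n]$ whose edges are present independently with probability $p=p(n)$. We write a.a.s.\ (asymptotically almost surely) for ``with probability tending to one as $n\to\infty$''. Logarithms have base $e$, and $x_+=\max\{x,0\}$. A \emph{bisection} splits the vertices into two parts whose sizes differ by at most one. It is \emph{internal} if every vertex has at least half of its neighbours in its own part, and \emph{external} if every vertex has at least half of its neighbours in the other part.

\begin{theorem}\label{main:conjecture}
For every $p=p(n)\in[0,1]$, a.a.s.\ $G_{n,p}$ has an external bisection. If $n(1-p)-\log n\to\infty$, then a.a.s.\ it also has an internal bisection.
\end{theorem}

This proves \cite[Conjecture~1.2]{ACKK}.

\subsection{The threshold near the complete graph}

For even $n$, an isolated vertex of the complement prevents an internal bisection. For odd $n$ such a vertex can be placed in the larger part, and the obstruction is an \emph{isolated edge} of the complement, that is, a component with two vertices. These two obstructions determine the threshold.

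\begin{theorem}\label{main:threshold}
For $p=p(n)\in[0,1]$, put
\[
 x_n=\begin{cases}
 n(1-p)-\log n,&n\text{ even},\\
 2n(1-p)-\log n-\log\log n+\log4,&n\text{ odd}.
 \end{cases}
\]
Then $G_{n,p}$ has an internal bisection with probability $\exp(-e^{-x_n})+o(1)$.
\end{theorem}

The conjectured condition is thus sharp for even $n$. For odd $n$, half as many missing edges suffice.

\subsection{Margins}

A \emph{signing} $\sigma$ assigns $\sigma_v\in\{-1,1\}$ to each vertex. Put $\sigma(S)=\sum_{v\in S}\sigma_v$, and call $\sigma$ \emph{balanced} if the sum of all its signs is $0$ or $1$. Fix $\kappa\in\{-1,1\}$ and define the \emph{margin} of $v$ by
\[
 M_v(\sigma)=\kappa\sigma_v\sum_{u\sim v}\sigma_u.
\]
A signing is \emph{stable} if all margins are nonnegative. Stable balanced signings are the internal bisections when $\kappa=1$ and the external bisections when $\kappa=-1$. The threshold in Theorem~\ref{main:threshold} requires positive margins in the complement, which the next theorem supplies.

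\begin{theorem}\label{main:margin}
There is an absolute constant $\gamma_0>0$ with the following property. If $\frac25\log n\le nq\le n/2$ and $\kappa\in\{-1,1\}$, then a.a.s.\ $G_{n,q}$ has a balanced signing with
\[
 M_v(\sigma)\ge\min\{\deg v,\ \gamma_0\sqrt{nq}\}\qquad(v\in V),
\]
in which every vertex of degree at most one is positive unless it lies in an isolated edge.
\end{theorem}

At $q=1/2$ the best constant is identified in \cite{MSS}. We do not optimize $\gamma_0$.

\subsection{The argument}

Throughout the proofs, $q\le1/2$ and
\[
 d=nq(1-q).
\]
Our main estimate, Proposition~\ref{prop:transfer}, applies whenever $d\to\infty$. It gives exponentially many nearly orthogonal balanced signings, each with margins of order $\sqrt d$ at all but $n\exp(-d^{1/5})$ vertices.

The method resembles the joint count of Jafari \cite[Sections~1.3 and~3]{J}. To pass from a dense bisection of a random regular graph to all of its cut inequalities, Jafari counts the bisection and a violating set as a single object. This overcomes the dependence of the bisection on the graph. Our violating set contains the vertices whose margins are too small. We count this set and its signs together with a family of bisections determined by the graph outside it. The edges at the set are then still unexposed, and we use them to select the members of the family in which most violations disappear. No vertex changes sides, so the balance stays exact.

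The initial family comes from a second moment. Related moments for locally optimal signings appear in \cite{ADLO,GL,DGZ,MSS}. We choose weights for which the overlap exponent has an elementary bound. Concentration raises the success probability, as in Frieze \cite{Fri}, and Lindeberg's method changes the edge distribution, as in \cite{DGZ}. The idea of imposing one half-space at a time on an exponentially large family comes from work on the perceptron by Talagrand \cite{T}, Xu \cite{X}, and Nakajima and Sun \cite{NS}. There the constraints are independent of the family. Here our joint count restores that independence.

At logarithmic degree a union bound over violating sets is too expensive, and we average over them instead. At smaller degrees we recolour vertices and restore the balance with reserves, following the scheme of \cite[Appendix~D]{J}.

Section~\ref{sec:deduction} states the main estimate and reduces Theorems~\ref{main:conjecture} and~\ref{main:threshold} to three ranges of degrees. Section~\ref{sec:pairs} constructs the initial family, and Section~\ref{sec:joint} proves the main estimate. Section~\ref{sec:log} proves Theorem~\ref{main:margin}, and Section~\ref{sec:reserves} treats the smaller degrees. Appendix~\ref{app:overlap} bounds the overlap exponent.

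\section{Exact bisections from margins}\label{sec:deduction}

Complementation reduces all our questions to densities at most one half.

\begin{lemma}[The complement criterion]\label{lem:complement}
Let $H$ be the complement of $G$, and let $\sigma$ be balanced.
\begin{enumerate}
\item If $\sigma$ is internal for $H$, then it is external for $G$.
\item Compute margins in $H$ with $\kappa=-1$. For even $n$, the signing is internal for $G$ if and only if all margins are at least one. For odd $n$, it is internal for $G$ if and only if all margins are nonnegative and every negative vertex has margin at least two.
\item The graph $G$ has no internal bisection if $n$ is even and $H$ has an isolated vertex, or if $n$ is odd and $H$ has an isolated edge.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two assertions follow from
\[
 \sigma_v\sum_{u\sim_G v}\sigma_u=\sigma_v\sigma(V)-1-\sigma_v\sum_{u\sim_H v}\sigma_u .
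\]
An isolated vertex has margin zero. For odd $n$, a vertex of degree one in $H$ must be positive, so the ends of an isolated edge would have margin $-1$.
\end{proof}

\subsection{Sparse sets}

The following closure argument is standard; compare \L uczak \cite{Lu}.

\begin{lemma}\label{lem:sparse}
Let $nq\le\log^7n$.
\begin{enumerate}
\item For each $0<\epsilon\le1$ there is $c>0$ such that, a.a.s., every $T\subseteq V$ with $|T|\le cn(1+nq)^{-1-1/\epsilon}$ spans at most $(1+\epsilon)|T|$ edges of $G_{n,q}$.
\item If $d\to\infty$, then a.a.s.\ every $T$ with $|T|\le n/d^4$ spans at most $3|T|/2$ edges. Moreover, every such $T$ lies in a set $B$, its closure, such that $|B|\le2|T|$ and each vertex outside $B$ has at most two neighbours in $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
The expected number of sets of size $t$ violating (1) is at most
\[
 \left[\frac{en}t\left(\frac{etq}2\right)^{1+\epsilon}\right]^t
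 \le\left[6(t/n)^{\epsilon}(nq)^{1+\epsilon}\right]^t.
\]
The last bracket is at most $1/2$ when $c$ is small, and it tends to zero for each fixed $t$. The sum over $t$ is therefore $o(1)$. For (2), take $\epsilon=1/2$, which covers all sets of size at most $3n/d^4$. Starting from $T$, repeatedly add a vertex with three neighbours in the current set. After $|T|+1$ additions, a set of size $2|T|+1$ would span at least $3|T|+3$ edges. So the process stops earlier.
\end{proof}

\subsection{Large families of bisections}

An \emph{$\eta$-code} is a family of signings of a common subset of $[n]$ such that $|\langle\sigma,\sigma'\rangle|\le\eta n$ for any two distinct members. Every subfamily of an $\eta$-code is an $\eta$-code, so near-orthogonality survives selection.

\begin{proposition}[Main estimate]\label{prop:transfer}
There is an absolute constant $\gamma>0$ with the following property. For each $0<\eta\le1/4$ there is $c>0$ such that, if $d\to\infty$, then a.a.s.\ $G_{n,q}$ has an $\eta$-code of at least $e^{cn}$ balanced signings, each with at most $n\exp(-d^{1/5})$ vertices of margin less than $\gamma\sqrt d$.
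\end{proposition}

The proof occupies Sections~\ref{sec:pairs} and~\ref{sec:joint}. We complete these signings in different ways according to the degree, and we treat bounded degrees directly.
\begin{center}\small
\begin{tabular}{@{}lll@{}}\toprule
Range&Method&Result\\\midrule
$\frac25\log n\le nq\le n/2$&selection, averaged over violating sets&Theorem~\ref{main:margin}\\
$nq\to\infty$, $nq\le\log n$&recolouring, with tied vertices as reserves&Proposition~\ref{prop:growing}\\
$nq=O(1)$&recolouring, with isolated vertices as reserves&Proposition~\ref{prop:bounded}\\\bottomrule
\end{tabular}
\end{center}

\begin{proof}[Proof of Theorems~\ref{main:conjecture} and~\ref{main:threshold}]
Every sequence $q(n)\le1/2$ has a subsequence in one of the three ranges. The results in the table therefore show that $G_{n,q}$ a.a.s.\ has both an internal and an external bisection. This proves both theorems for $p\le1/2$.

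For $p>1/2$, the complement is $H=G_{n,q}$ with $q=1-p$. Lemma~\ref{lem:complement}(1) gives the external bisection. Suppose first that $nq\ge\frac25\log n$, and apply Theorem~\ref{main:margin} to $H$ with $\kappa=-1$. If $H$ has no isolated vertex, all margins are at least one. If $H$ has no isolated edge, every negative vertex has degree at least two, and hence margin at least two. By Lemma~\ref{lem:complement}, a.a.s.\ an internal bisection exists exactly when the obstruction in part (3) of that lemma is absent.

We now use the classical results of Erd\H os and R\'enyi \cite{ER}. The numbers of isolated vertices and of isolated edges are asymptotically Poisson when their means converge, and are a.a.s.\ positive when their means tend to infinity. These means are $n(1-q)^{n-1}$ and $\binom n2q(1-q)^{2n-4}$. Along a subsequence on which $x_n\to x\in[-\infty,\infty]$, the relevant mean tends to $e^{-x}$. This gives the stated probability.

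If $nq<\frac25\log n$, then $x_n\to-\infty$, and $H$ a.a.s.\ has an isolated vertex. For $nq\ge1/10$ it a.a.s.\ has an isolated edge as well. For $nq<1/10$ it a.a.s.\ has fewer than $n/10$ edges, and hence too few vertices of degree at least two to fill the negative side. So a.a.s.\ there is no internal bisection. This proves Theorem~\ref{main:threshold}, which contains the second assertion of Theorem~\ref{main:conjecture}.
\end{proof}

\section{The pair count and the initial family}\label{sec:pairs}

In this section and the next, $d\to\infty$. Let $W$ be the symmetric matrix with zero diagonal and entries
\[
 w_{uv}=\kappa(\mathbf 1_{u\sim v}-q)/\sqrt d\qquad(u\ne v).
\]
These weights have mean zero, variance $1/n$ and absolute value at most $d^{-1/2}$. Define the \emph{field} $h_v(\sigma)=\sigma_v\sum_uw_{uv}\sigma_u$. For balanced $\sigma$,
\begin{equation}\label{eq:field-margin}
 |M_v(\sigma)-\sqrt d\,h_v(\sigma)|=q\,|\sigma(V)-\sigma_v|\le1.
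\end{equation}

\begin{proposition}\label{prop:initial}
There is an absolute constant $0<g<1$ with the following property. For each $0<\eta<1$ there is $c>0$ such that, for every fixed $\epsilon>0$, a.a.s.\ there is an $\eta$-code of at least $e^{cn}$ balanced signings, each with at most $\epsilon n$ fields less than $g$.
\end{proposition}

The exponent $c$ does not depend on $\epsilon$. This will pay for the selections in Section~\ref{sec:joint}.

\subsection{Comparison with Gaussian weights}

\begin{lemma}\label{lem:comparison}
Let $F$ be a function of $k$ of the weights $w_{uv}$ with $u<v$.
\begin{enumerate}
\item If changing one weight changes $F$ by at most $\Lambda/\sqrt d$, then
\[
 \Pr(|F-\E F|\ge x)\le2\exp\left(-\frac{x^2}{2\Lambda^2k/n+\Lambda x/\sqrt d}\right).
\]
\item Let $F=\log\sum_ie^{\varphi_i}$ be a finite sum of this form. Suppose that each $\varphi_i$ is smooth, and that its $j$th derivative in any one variable is bounded by $\Lambda^j$ for $j=1,2,3$. Replacing the weights by independent $N(0,1/n)$ variables changes $\E F$ by $O(\Lambda^3k/(n\sqrt d))$.
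\end{enumerate}
\end{lemma}

\begin{proof}
The Doob martingale of $F$ has increments at most $\Lambda/\sqrt d$ and conditional variances at most $q(1-q)\Lambda^2/d=\Lambda^2/n$. Freedman's inequality \cite{Fre} gives (1). In (2), the third derivative of $F$ in one variable is $O(\Lambda^3)$. The two kinds of weights have the same first two moments, and their third absolute moments are at most $2/(n\sqrt d)$. Replace the weights one at a time and apply Taylor's formula.
\end{proof}

\subsection{The weighted count}

For parameters $g,\lambda>0$ and a standard normal variable $X$, put
\[
 f(x)=e^{-\lambda(2g-x)_+},\qquad
 \alpha=\frac{\E[Xf(X)]}{\E f(X)},\qquad
 \Phi=\log(2\E f(X))+\frac{\alpha^2}4 .
\]
The function $f$ is log-concave. Let $\bar h(\sigma)$ be the average field, and define
\[
 \omega(\sigma)=e^{-n|\bar h(\sigma)-\alpha|}\prod_vf(h_v(\sigma))\le1,\qquad
 Z=\sum_\sigma\omega(\sigma),\qquad
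 Z_\eta=\sum_{|\langle\sigma,\sigma'\rangle|>\eta n}\omega(\sigma)\omega(\sigma').
\]
Both sums run over balanced signings.

For $|\rho|<1$, let $X,Y$ be jointly normal with unit variances and correlation $\rho$. Put
\[
 I_\rho=\E[f(X)f(Y)],\qquad \mu_\rho=\E[Xf(X)f(Y)]/I_\rho,\qquad a=\frac{1+\rho}2,\quad b=\frac{1-\rho}2 .
\]
The overlap exponent is
\begin{equation}\label{eq:Psi}
 \Psi(\rho)=a\log\frac{I_\rho}{2aI_0}+b\log\frac{I_{-\rho}}{2bI_0}
 +\frac{\mu_\rho^2+\mu_{-\rho}^2}2-2\alpha(a\mu_\rho+b\mu_{-\rho})
 +\alpha^2\left(1+\frac{\rho^2}2\right).
\end{equation}
Appendix~\ref{app:overlap} proves the following bound.

\begin{lemma}\label{lem:overlap}
There are absolute constants $0<g<1$, $\lambda_0>0$ and $0<c_0<1/20$ such that, for all $\lambda\ge\lambda_0$,
\[
 0<\alpha<1,\qquad \Phi>1/7,\qquad \Psi(\rho)\le-c_0\rho^2\quad(|\rho|\le0.99).
\]
\end{lemma}

Fix this $g$ and any $\lambda\ge\lambda_0$.

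\begin{lemma}\label{lem:moments}
Replace $W$ by a symmetric matrix with independent centred Gaussian entries, of variance $1/n$ off the diagonal and $2/n$ on it. Then
\[
 \E Z=e^{n\Phi+o(n)},\qquad \E Z^2\le e^{2n\Phi+o(n)},\qquad
 \E Z_\eta\le e^{n(2\Phi-c_0\eta^2)+o(n)}.
\]
\end{lemma}

\begin{proof}
We begin with an exponential moment. Suppose that $\xi$ has mean $\mu$ and a log-concave density with respect to $N(0,a)$. Its exponential tilts have densities of the same kind, so their variances are at most $a$ by the Brascamp--Lieb inequality \cite[Theorem~4.1]{BL}. Integrating twice gives $\E e^{t(\xi-\mu)}\le e^{at^2/2}$. Let $m$ be the average of $an$ independent copies of $\xi$, and let $X$ be an independent standard normal variable. For real $y$,
\begin{equation}\label{eq:quadratic}
 \E e^{n(m-y)^2/4}=\E e^{X\sqrt{n/2}\,(m-y)}
 \le\E e^{X\sqrt{n/2}\,(\mu-y)+X^2/4}=\sqrt2\,e^{n(\mu-y)^2/2}.
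\end{equation}

\paragraph{One signing.}
Multiplying each $w_{uv}$ by $\sigma_u\sigma_v$ preserves the law of $W$, so we may compute as if $\sigma$ were constant. The fields have covariance matrix $I+\mathbf 1\mathbf 1^T/n$. Their density with respect to independent standard normal variables is $2^{-1/2}e^{n\bar h^2/4}$. Hence
\[
 \E\omega(\sigma)=2^{-1/2}(\E f(X))^n\,\widetilde\E\,e^{n(\bar h^2/4-|\bar h-\alpha|)},
\]
where under $\widetilde\E$ the fields are independent normal variables reweighted by $f$, each of mean $\alpha$. The law of large numbers bounds the last expectation below by $e^{n\alpha^2/4-o(n)}$. Since
\[
 \bar h^2/4-|\bar h-\alpha|\le\alpha^2/4+(\bar h-\alpha)^2/4,
\]
inequality \eqref{eq:quadratic} bounds it above by $\sqrt2e^{n\alpha^2/4}$. There are $2^{n-o(n)}$ balanced signings, which gives the first assertion.

\paragraph{Two signings.}
Let $\langle\sigma,\sigma'\rangle=\rho n$ with $|\rho|\le0.99$. The signings agree on a class $V_+$ of size $an$ and disagree on a class $V_-$ of size $bn$. After the same change of signs,
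\[
 h_v(\sigma)=A_v+B_v,\qquad h_v(\sigma')=A_v-B_v,
\]
where $A_v$ sums the weights from $v$ to its own class and $B_v$ sums those to the other class. The restrictions of $A$ to the two classes and the vector $B$ are independent. Let $m_\pm$ be the average of $A$ on $V_\pm$. The average of $\bar h(\sigma)$ and $\bar h(\sigma')$ is $am_++bm_-$, so
\[
 \omega(\sigma)\omega(\sigma')\le e^{-n\alpha(am_++bm_--\alpha)}F_A(B),\qquad
 F_A(B)=\prod_vf(A_v+B_v)f(A_v-B_v).
\]

We next make all coordinates independent. Let $B'$ have independent centred normal coordinates, of variance $b$ on $V_+$ and $a$ on $V_-$. The vector $B$ lists the row and column sums of a Gaussian array. Subtracting the two class averages from $B$, or from $B'$, gives vectors with the same law. We denote this centred vector by $B^0$; in both cases it is independent of the averages.

For fixed $A$, the function $F_A$ is even and log-concave. Pr\'ekopa's theorem \cite{Pr}, that marginals of log-concave functions are log-concave, shows that $y\mapsto\E F_A(B^0+y)$ has the same two properties. It is therefore largest at zero, and $\E F_A(B)\le\E F_A(B^0)$. Markov's inequality gives $\|B'-B^0\|_1\le2\sqrt n$ with probability at least $1/2$, and $\log F_A$ is $2\lambda$-Lipschitz for this norm. Thus
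\[
 \E F_A(B)\le2e^{4\lambda\sqrt n}\,\E F_A(B').
\]
On $V_+$, the density of $A$ with respect to independent $N(0,a)$ variables is $2^{-1/2}e^{nm_+^2/4}$. On $V_-$, its density with respect to independent $N(0,b)$ variables is $2^{-1/2}e^{nm_-^2/4}$.

In the independent model, the pair $(A_v+B'_v,A_v-B'_v)$ has unit variances and correlation $\pm\rho$ on $V_\pm$. Reweight each pair by its two factors $f$. We obtain
\[
 \E\,\omega(\sigma)\omega(\sigma')\le e^{n\alpha^2+o(n)}I_\rho^{an}I_{-\rho}^{bn}\,
 \widetilde\E\,e^{n(m_+^2/4-\alpha am_+)}\;\widetilde\E\,e^{n(m_-^2/4-\alpha bm_-)}.
\]
Under the new law, $A_v$ has mean $\mu_{\pm\rho}$ and, again by Pr\'ekopa's theorem, a log-concave density with respect to its original law. Apply \eqref{eq:quadratic} with $y=2\alpha a$ and $y=2\alpha b$. The product of the last two expectations is at most
\[
 2\exp\left(n\left[\tfrac12(\mu_\rho-2\alpha a)^2+\tfrac12(\mu_{-\rho}-2\alpha b)^2-\alpha^2(a^2+b^2)\right]\right).
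\]
There are at most $4^n(2a)^{-an}(2b)^{-bn}$ pairs with this overlap. Their total expected weight is consequently at most $\exp(n[2\Phi+\Psi(\rho)]+o(n))$, uniformly in $\rho$.

\paragraph{Large overlaps.}
For fixed $\sigma$, at most $2(200e)^{n/200}\le e^{n/20}$ signings have $|\rho|>0.99$ when $n$ is large. As $\omega\le1$, these pairs contribute at most $e^{n/20}\E Z$, which is less than $e^{n(2\Phi-1/20)}$. Sum over the overlaps and apply Lemma~\ref{lem:overlap}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:initial}]
In the Gaussian model, the Paley--Zygmund inequality gives $Z\ge\E Z/2$ with probability $e^{-o(n)}$. The function $\log Z$ is $O_\lambda(\sqrt n)$-Lipschitz in the standardized entries. By Gaussian concentration \cite[Theorem~5.6]{BLM}, it deviates from its mean by $\zeta n$ with exponentially small probability, for each fixed $\zeta>0$. Hence $\E\log Z=n\Phi+o(n)$. Jensen's inequality gives $\E\log Z_\eta\le n(2\Phi-c_0\eta^2)+o(n)$.

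Deleting the diagonal changes these expectations by $O_\lambda(\sqrt n)$. Now replace $x_+$ and $|x|$ by smooth functions that lie within $\zeta$ of them and have bounded derivatives of the first three orders. This changes $\log Z$ and $\log Z_\eta$ by $O_\lambda(\zeta n)$. One weight enters two fields, and enters $\bar h$ with coefficient $\pm2/n$. So Lemma~\ref{lem:comparison}(2) applies with $\Lambda=O_{\lambda,\zeta}(1)$, and its error is $o(n)$. Letting $\zeta\to0$ transfers both expectation bounds to $G_{n,q}$. Lemma~\ref{lem:comparison}(1) then gives, a.a.s.,
\[
 Z\ge e^{n\Phi-o(n)},\qquad Z_\eta/Z^2\le e^{-c_0\eta^2n+o(n)}.
\]

Put $c=c_0\eta^2/3$, and draw $\lceil e^{cn}\rceil$ independent signings with probabilities $\omega(\sigma)/Z$. By the second bound, they are distinct and form an $\eta$-code with probability $1-o(1)$. Each draw has weight less than $e^{-n}$ with probability at most $(2/e)^n/Z$, so with probability $1-o(1)$ this never happens. A signing of weight at least $e^{-n}$ has at most $n/(\lambda g)$ fields less than $g$. Take $\lambda\ge\max\{\lambda_0,1/(g\epsilon)\}$.
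\end{proof}

\section{The joint count and the removal of violations}\label{sec:joint}

We prove Proposition~\ref{prop:transfer} by repeatedly halving the number of small fields. For $D\subseteq V$, put
\[
 h_v^D(\sigma)=\sigma_v\sum_{u\notin D}w_{uv}\sigma_u .
\]

\subsection{The influence of a small set}

For $1\le m\le n$, put
\[
 L(m)=\log\frac{en}m,\qquad
 \delta(m)=7\left(\sqrt{\frac{mL(m)}n}+\frac{L(m)}{\sqrt d}\right).
\]
The number of vectors in $\{-1,0,1\}^n$ with at most $m$ nonzero coordinates is at most $e^{2mL(m)}$. Also $\sum_{m\le n}e^{-mL(m)}=o(1)$. Sellke \cite{Se} uses an estimate similar to the next one to show that signings with large fields are surrounded by energy barriers.

\begin{lemma}\label{lem:bilinear}
A.a.s., for every $m$, all $x,y\in\{-1,0,1\}^n$ with at most $m$ nonzero coordinates satisfy $|x^TWy|\le m\delta(m)$.
\end{lemma}

\begin{proof}
The sum $\sum_{u<v}w_{uv}(x_uy_v+x_vy_u)$ has variance at most $2m^2/n$, and its terms are bounded by $2/\sqrt d$. By Bernstein's inequality, its absolute value exceeds $m\delta(m)$ with probability at most $2e^{-5mL(m)}$. Sum over $x$, $y$ and $m$.
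\end{proof}

\subsection{Selection at one vertex}

\begin{lemma}\label{lem:one-vertex}
There is an absolute constant $K$ such that the following holds for large $d$. Let $1\le L\le2d^{1/5}$ and $v\in D\subseteq V$. Let $\mathcal C$ be a fixed $1/4$-code of at least $2e^{KL}$ signings of $V$ that agree on $D$. With probability at least $1-e^{-40L}$, a proportion at least $e^{-2KL}$ of its members satisfy $h_v^D\ge1$.
\end{lemma}

\begin{proof}
Put $N=\lceil e^{KL}\rceil$. Fix $N$ members of $\mathcal C$, and let $T$ be their largest value of $h_v^D$. Any two of them differ in at least $3n/8$ coordinates, all outside $D$. With Gaussian weights, the difference of their values therefore has variance at least $3/2$. Sudakov's inequality \cite[Theorem~13.4]{BLM} then gives $\E T\ge c_1\sqrt{\log N}$, for an absolute constant $0<c_1<1$.

With $\beta=\log N$, the quantity $\beta^{-1}\log\sum e^{\beta h_v^D}$, summed over these members, lies in $[T,T+1]$. By Lemma~\ref{lem:comparison}(2), its expectations for the two kinds of weights differ by $O(\beta^2/\sqrt d)=o(1)$. Hence $\E T\ge c_1\sqrt{KL}-2$ for the original weights. Lemma~\ref{lem:comparison}(1), with $\Lambda=1$ and $k\le n$, gives
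\[
 \Pr(T<1)\le2\exp\left(-\tfrac13(c_1\sqrt{KL}-3)^2\right)\le\tfrac12e^{-40L}
\]
if $K$ is a sufficiently large constant.

Suppose that the proportion in the lemma is less than $e^{-2KL}\le1/(2N)$. Then a uniformly chosen set of $N$ members has $T<1$ with probability at least $1/2$. Averaging the last display over these sets completes the proof.
\end{proof}

\subsection{Proof of the main estimate}

\begin{proof}[Proof of Proposition~\ref{prop:transfer}]
Take $g$ and $c$ from Proposition~\ref{prop:initial}. For a small constant $\epsilon>0$, define
\[
 m_0=\lfloor\epsilon n\rfloor,\qquad m_{j+1}=\lfloor m_j/2\rfloor,
\]
and let $J$ be the first index with $m_J\le n\exp(-d^{1/5})$. For $j<J$ we have $m_j\ge1$. Put $L_j=L(2m_j)$ and $\delta_j=\delta(2m_j)$, and define
\[
 g_0=g,\quad g_{j+1}=g_j-11\delta_j,\qquad
 \ell_0=cn,\quad \ell_{j+1}=\ell_j-(4K+4)m_jL_j .
\]
Both $J$ and the $L_j$ are at most $2d^{1/5}$, so
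\[
 \sum_{j<J}\delta_j=O\bigl(\sqrt{\epsilon\log(1/\epsilon)}+d^{-1/10}\bigr),\qquad
 \sum_{j<J}m_jL_j=O\bigl(\epsilon\log(1/\epsilon)\,n\bigr).
\]
Fix $\epsilon$ so small that $g_J\ge g/2$ and $\ell_J\ge cn/2$ for large $n$. We show that a.a.s.\ the following holds for every $j\le J$.
\begin{quote}
$(\ast)_j$\quad There is an $\eta$-code of at least $e^{\ell_j}$ balanced signings, each with at most $m_j$ fields less than $g_j$.
\end{quote}
Proposition~\ref{prop:initial} gives $(\ast)_0$. By \eqref{eq:field-margin}, the statement $(\ast)_J$ proves the proposition with $\gamma=g/3$ and with $c/2$ in place of $c$.

\paragraph{The joint count.}
Fix $j<J$, and abbreviate $m=m_j$, $L=L_j$ and $\delta=\delta_j$. Consider a pair $(D,\tau)$, where $|D|\le2m$ and $\tau$ is a signing of $D$. There are at most $e^{4mL}$ such pairs. Among the balanced signings that extend $\tau$ and satisfy
\begin{equation}\label{eq:outside}
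 h_u^D(\sigma)\ge g_j-3\delta\qquad(u\notin D),
\end{equation}
choose a largest $\eta$-code by a fixed rule. This code depends only on $\tau$ and $G-D$. Call the pair \emph{rich} if the code has at least $e^{\ell_j-4mL}$ members.

For a rich pair, visit the vertices $v\in D$ in increasing order and expose the edges from $v$ to $V\setminus D$. If a proportion at least $e^{-2KL}$ of the current code has $h_v^D\ge1$, keep only these members. Otherwise leave the code unchanged and say that $v$ \emph{fails}. The code always retains at least $e^{\ell_{j+1}}\ge e^{cn/2}$ members. The edges exposed at $v$ are independent of everything seen earlier. By Lemma~\ref{lem:one-vertex}, the conditional probability that $v$ fails is at most $e^{-40L}$.

Thus the expected number of triples consisting of a rich pair and $\lceil m/4\rceil$ of its failing vertices is at most
\[
 e^{4mL}\,2^{2m}\,e^{-10mL}\le e^{-4mL}.
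\]
The $m_j$ are distinct, so the sum of these bounds over $j<J$ is $o(1)$. Hence a.a.s., for all $j$ simultaneously, every rich pair has fewer than $m_j/4$ failures. We assume this event and the conclusion of Lemma~\ref{lem:bilinear}. The rest of the argument is deterministic.

\paragraph{Finding a rich pair.}
Assume $(\ast)_j$, and let $\sigma$ be a member of its code. Start with the set $D_0$ of vertices whose fields are less than $g_j$. While some vertex $u$ outside the current set $D$ violates \eqref{eq:outside}, add it to $D$. Each added vertex satisfies
\[
 \sigma_u\sum_{v\in D}w_{uv}\sigma_v=h_u-h_u^D>3\delta .
\]
Suppose that $m$ vertices are added. Let $x$ and $x_0$ be the restrictions of $\sigma$ to the resulting set and to $D_0$, extended by zero. Summing the last inequality gives
\[
 3m\delta<\tfrac12(x^TWx-x_0^TWx_0)\le2m\delta,
\]
a contradiction. The process therefore ends with $|D|\le2m$ and with \eqref{eq:outside} satisfied. At least $e^{\ell_j-4mL}$ members of the code produce the same pair $(D,\sigma|_D)$, and this pair is rich.

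\paragraph{Restoring the set.}
Run the selection for this rich pair $(D,\tau)$, and extend $\tau$ by zero. For every surviving signing and every $v\in V$,
\[
 h_v=h_v^D+\sigma_v(W\tau)_v .
\]
Fewer than $m/4$ vertices have $|(W\tau)_v|>8\delta$. Otherwise a vector $y$ of suitable signs on $\lceil m/4\rceil$ of them would satisfy $y^TW\tau>2m\delta$. Every other vertex that did not fail has field at least $g_j-11\delta$. So each survivor has fewer than $m/2$ fields below $g_{j+1}$, which proves $(\ast)_{j+1}$.
\end{proof}

\section{Positive margins at logarithmic degree}\label{sec:log}

We prove Theorem~\ref{main:margin} with $\gamma_0=\gamma/2$. If $d\ge\log^6n$, then $n\exp(-d^{1/5})<1$, and Proposition~\ref{prop:transfer} already gives the result. By passing to subsequences, we may assume that
\[
 \nu:=nq\ge\tfrac25\log n,\qquad d\le\log^6n .
\]
In particular $d\sim\nu$. Fix $\eta>0$ with $2(13\eta)^{1/4}\le e^{-600}$, and take $c$ from Proposition~\ref{prop:transfer}. The proof has four steps.
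\begin{enumerate}
\item We prescribe the signs of the vertices of low degree and of their neighbours.
\item We find a small set $D$, containing these vertices, such that $G-D$ carries a large code with no small margins.
\item We choose signs on $D$ that barely affect the other vertices.
\item We select from the code at each vertex of $D$, and show that this succeeds for some $D$.
\end{enumerate}
Every choice below is made by a fixed rule from the data named. If no choice has the required properties, the rule returns a default value determined by the same data.

\subsection{Vertices of low degree}

Call a vertex \emph{low} if its degree is less than $\nu/100$, and \emph{light} if its degree is at most $\nu/100+1$. A.a.s.\ the following hold.
\begin{itemize}
\item[(T1)] The maximum degree is at most $10\nu$.
\item[(T2)] There are at most $n^{2/3}$ light vertices. None lies on a cycle of length at most four, and no connected subgraph with at most seven vertices contains three of them.
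\item[(T3)] The conclusions of Lemma~\ref{lem:sparse}(2) hold.
\end{itemize}
Chernoff's bound gives (T1). For (T2), fix a set of at most seven vertices. Their numbers of neighbours outside the set are independent, and each is at most $\nu/100+1$ with probability at most $e^{-0.94\nu}\le n^{-3/8}$. The expected numbers of light vertices, of forbidden cycles and of forbidden trees are therefore $O(n^{5/8})$, $O(\nu^4n^{-3/8})$ and $O(\nu^6n^{-1/8})$.

Let $P$ consist of the low vertices and their neighbours, so that $|P|\le n^{0.7}$. By (T2), a vertex outside $P$ has at most two neighbours in $P$.

Consider the graph on $P$ formed by the edges that meet low vertices. By (T2), each component is a tree containing one or two low vertices. Choose signs $\tau$ on each tree with $\kappa\tau_u\tau_v=1$ along its edges. Two vertices of degree one in the same tree either form an isolated edge or have a common neighbour, and in the second case they receive the same sign. So we can make every vertex of degree at most one positive, except in isolated edges. These signs depend only on the low vertices and the edges at them. In any extension of $\tau$, a low vertex $v$ has margin $\deg v$.

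\subsection{Admissible sets}

Call $D\subseteq V$ \emph{admissible} if $P\subseteq D$, the size of $D$ is even and lies in $[n^{3/4},n/d^{10}]$, and $G-D$ has a $2\eta$-code of at least $e^{cn/2}$ balanced signings whose margins in $G-D$ are all at least $\gamma\sqrt d-3$. Let $\mathcal A$ be the family of admissible sets.

\begin{lemma}\label{lem:admissible}
A.a.s.\ $\mathcal A$ is nonempty.
\end{lemma}

\begin{proof}
Let $\sigma$ belong to the code of Proposition~\ref{prop:transfer}. Take the union of $P$, the vertices of margin less than $\gamma\sqrt d$, and any $\lceil n^{3/4}\rceil$ vertices. This set has size at most $n/d^{20}$. Let $B$ be its closure. Add $|\sigma(B)|$ further vertices, no two with a common neighbour, to obtain a set $D$ with $\sigma(D)=0$. They can be chosen greedily from the appropriate sign class, by (T1). Every vertex outside $D$ has at most three neighbours in $D$, and $|D|\le4n/d^{20}$.

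There are only $e^{o(n)}$ sets of this size, so at least $e^{cn/2}$ members give the same $D$. Their restrictions to $V\setminus D$ are balanced, and their inner products have absolute value at most $\eta n+|D|\le2\eta n$.
\end{proof}

\subsection{Signs on an admissible set}

For $D\in\mathcal A$, let $U$ be the set of vertices outside $D$ with at least two neighbours in $D$.

\begin{lemma}\label{lem:discrepancy}
Under \textup{(T1)--(T3)}, the signs on $P$ extend to a signing $\tau$ of $D$ with
\[
 \tau(D)=0,\qquad |\tau(N(u)\cap D)|\le20\quad(u\notin D).
\]
The extension can be chosen as a function of $D$, the signs on $P$ and the graph $G[D\cup U]$.
\end{lemma}

\begin{proof}
Only vertices $u\in U$ impose a condition, which gives the last assertion. Since $|D\cup U|\le n/d^8$, every subgraph of $G[D\cup U]$ has a vertex of degree at most three. We can therefore orient this graph with outdegrees at most three. For $u\in U$, let $S_u$ be the set of its in-neighbours in $D\setminus P$.

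We use the theorem of Beck and Fiala \cite{BF} in the following form. If each element lies in at most $t$ sets, then any vector with entries in $[-1,1]$ can be rounded to signs so that its sum over each set changes by less than $2t$. Apply this with $t=4$ to the sets $S_u$ and the whole set $D\setminus P$, starting from the constant vector $-\tau(P)/|D\setminus P|$. The initial sum over each $S_u$ has absolute value at most one. After rounding, $|\tau(S_u)|\le9$, and $\tau(D)$ is even and has absolute value less than eight. Reversing at most three signs outside $P$ gives $\tau(D)=0$ and $|\tau(S_u)|\le15$. Besides $S_u$, the vertex $u$ has at most three out-neighbours and at most two neighbours in $P$.
\end{proof}

\subsection{Averaging over the violating set}

For each $D\in\mathcal A$, choose a code as in the definition of admissibility, using only $G-D$. Extend its members by $\tau$. Visit the vertices of $D$ that are not low, in increasing order. At $v$, keep the members with $M_v\ge\nu/500$. If this leaves a proportion less than $4^{-10\nu}$, say that the selection \emph{stops at $v$}.

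Let $\mathcal T$ be the event that (T1)--(T3) hold and $\mathcal A$ is nonempty. If $\mathcal T$ holds and the selection for some $D$ never stops, then any survivor proves Theorem~\ref{main:margin}. Indeed, it is balanced, its margins outside $D$ are at least $\gamma\sqrt d-23$, and each $v\in D$ has margin equal to $\deg v$ or at least $\nu/500$.

\paragraph{The averaging inequality.}
Fix $v\in V$. Let $Q_v$ be the set of vertices with degree less than $\nu/100$ in $G-v$. Let $\mathcal G_v$ be the $\sigma$-field generated by $G-v$ and the edges from $v$ to $Q_v$. It determines the low vertices other than $v$ and all edges at them.

Repeat the definitions of $P$, of admissibility and of the selection with $v$ declared not to be low. Let $\mathcal A_v$ be the resulting family of admissible sets that contain $v$. For $D\in\mathcal A_v$, let $\mathcal E(v,D)$ be the event that $\mathcal T$ holds, $v$ is not low, and the selection for $D$ stops at $v$.

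Since $G-D\subseteq G-v$ whenever $v\in D$, the family $\mathcal A_v$ is determined by $\mathcal G_v$. If $v$ is not low, then $\mathcal A_v=\{D\in\mathcal A:v\in D\}$, and in particular $|\mathcal A_v|\le|\mathcal A|$. Suppose that $\mathcal T$ holds and every selection stops. Assigning each $D$ to the vertex at which it stops gives
\begin{equation}\label{eq:average}
 1=\sum_{D\in\mathcal A}\frac1{|\mathcal A|}
 \le\sum_{v:\,\mathcal A_v\ne\varnothing}\frac1{|\mathcal A_v|}\sum_{D\in\mathcal A_v}\mathbf 1_{\mathcal E(v,D)}.
\end{equation}
We will show that
\begin{equation}\label{eq:stop}
 \Pr(\mathcal E(v,D)\mid\mathcal G_v)\le2n^{-2}\qquad(D\in\mathcal A_v).
\end{equation}
The right side of \eqref{eq:average} then has expectation at most $2/n$, and the theorem follows.

\paragraph{The edges that determine the code.}
Condition on $\mathcal G_v$, fix $D\in\mathcal A_v$, and put
\[
 Y=Q_v\cup D\cup N_{G-v}(D\setminus\{v\}).
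\]
All vertices of $Q_v$ are light. On $\mathcal T$ we therefore have $|Y|\le n/d^8$, and $v$ has at most two neighbours in $Q_v$. Both conditions are determined by $\mathcal G_v$, so we may assume them. The probability that $v$ has at least $\nu/1000$ neighbours in $Y$ is at most
\[
 (q|Y|)^{\nu/1000-2}\le(2d^{-7})^{\nu/1000-2}\le n^{-2}.
\]

Condition also on $N(v)\cap Y$, assumed to have fewer than $\nu/1000$ elements, and on $k=|N(v)\setminus Y|$. On $\mathcal E(v,D)$ we must have $9\nu/1000\le k\le10\nu$, so assume this too. Every vertex of $U$ has a neighbour in $D\setminus\{v\}$, and hence $D\cup U\subseteq Y$. The conditioning thus determines $G[D\cup U]$, the signs $\tau$, and the neighbourhoods of all vertices in $D\setminus\{v\}$. It follows that it determines whether the selection reaches $v$, and the code that arrives there. The remaining neighbours of $v$ form a uniformly random $k$-subset of $V\setminus Y$.

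\paragraph{The remaining edges.}
Reveal these $k$ neighbours in random order, and pass to smaller codes as follows. Every code that occurs will have at least $e^{cn/2}4^{-10\nu|D|}\ge1/\eta$ members. The average $\bar\sigma$ of such a code, restricted to $V\setminus D$, satisfies
\[
 \|\bar\sigma\|_2^2\le\eta n+2\eta n .
\]
Call $u$ \emph{biased} for the current code if $|\bar\sigma_u|>1/2$. There are at most $12\eta n$ biased vertices, so the next neighbour $u$ is biased with conditional probability at most $13\eta$. If it is biased, keep the whole code. Otherwise keep the members with $\sigma_u=\kappa\tau_v$, which make up at least a quarter of it.

Suppose that fewer than $k/4$ of the neighbours are biased when revealed. Then a proportion at least $4^{-k}$ remains, and all remaining members satisfy $M_v\ge k/2-\nu/1000\ge\nu/500$. So the selection does not stop at $v$. The probability of at least $k/4$ biased neighbours is at most
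\[
 2^k(13\eta)^{k/4}\le e^{-600k}\le e^{-5.4\nu}\le n^{-2}.
\]
This proves \eqref{eq:stop} and completes the proof of Theorem~\ref{main:margin}.\qed

\section{Reserves at small degree}\label{sec:reserves}

At smaller degrees we need only nonnegative margins. A vertex whose neighbours have sign sum zero may then take either sign, and such vertices can restore the balance after a recolouring.

\subsection{Growing degree}

\begin{proposition}\label{prop:growing}
If $nq\to\infty$ and $nq\le\log n$, then for either $\kappa$, a.a.s.\ $G_{n,q}$ has a stable balanced signing.
\end{proposition}

\begin{proof}
Fix a set $R$ of $r=2\lfloor n/d^3\rfloor$ vertices, so that $rq\le4/d^2$. By Proposition~\ref{prop:transfer}, a.a.s.\ $G-R$ has a balanced signing $\sigma$ in which at most $n/d^{11}$ vertices have margin less than $\gamma\sqrt d/2$. Choose $\sigma$ before exposing the edges at $R$.

\paragraph{The vertices to be recoloured.}
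Let $D$ be the set of vertices outside $R$ with at least six neighbours in $R$. The expected number of edges between $D$ and $R$ is at most $6n\binom r6q^6=O(n/d^{12})$, so a.a.s.\ there are at most $n/d^{11}$ of them. Let $B$ be the closure in $G-R$ of the union of $D$ and the vertices of small margin. Then $|B|\le4n/d^{11}$, and at most $21n/d^{11}$ edges join $B$ to $R$.

Let $R'$ be the set of vertices of $R$ with a neighbour in $B\cup R$. The expected number with a neighbour in $R$ is $O(r/d^2)$. Hence a.a.s.\ $|B|+|R'|\le r/d$.

\paragraph{The ties.}
For $v\in R$, put $S_v=\sigma(N(v)\setminus R)$. Given $G-R$, these variables are independent. Each is the difference of two independent $\operatorname{Bin}(\lfloor(n-r)/2\rfloor,q)$ variables, plus an independent Bernoulli$(q)$ term if $n$ is odd. Thus $|\E\sgn S_v|\le q$. By Chebyshev's inequality, each binomial variable has at least half of its mass on $O(\sqrt d)$ values. Cauchy--Schwarz then gives $\Pr(S_v=0)\ge c_2/\sqrt d$ for an absolute constant $c_2>0$. Since $r\ge n/\log^3n$, a.a.s.
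\[
 \Bigl|\sum_{v\in R}\sgn S_v\Bigr|\le\frac rd,\qquad
 |\{v\in R:S_v=0\}|\ge\frac{c_2r}{2\sqrt d}.
\]

\paragraph{The final signing.}
Keep the signs outside $B\cup R$. Each of these vertices has at most two neighbours in $B$ and at most five in $R$. Its final margin is therefore at least $\gamma\sqrt d/2-9>0$.

On $B\cup R'$, choose the signs to maximize $\kappa\sum_{uv\in E(G)}\sigma_u\sigma_v$. No edge joins this set to $R\setminus R'$, so the choice does not involve the signs there. By maximality, all margins on $B\cup R'$ are nonnegative.

A vertex $v\in R\setminus R'$ has no neighbour in $B\cup R$. Give it the sign $\kappa\sgn S_v$ if $S_v\ne0$. The signs assigned so far have a sum of absolute value at most $4r/d$. At least $c_2r/(2\sqrt d)-r/d>4r/d$ vertices remain, and each has margin zero with either sign. Choose their signs to make the total zero or one.
\end{proof}

\subsection{Bounded degree}

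Here we prove a cut inequality that confines local improvement to a small set. Let $\partial T$ be the set of edges with exactly one end in $T$. Reversing the signs on $T$ increases the number of edges with $\kappa\sigma_u\sigma_v=-1$ by
\[
 \cost(T)=\kappa\sum_{uv\in\partial T}\sigma_u\sigma_v .
\]
The cost of a single vertex is its margin. The next lemma extends the batch recolouring of \cite{ACKK} from vertices to connected sets.

\begin{lemma}\label{lem:sweeps}
Fix integers $\Delta,k\ge1$ and $\epsilon>0$, and let $n$ be large. Every graph with at most $n$ vertices and maximum degree at most $\Delta$ has a signing and a vertex set $X$ with the following properties. The signs have sum of absolute value at most $\epsilon n$, we have $|X|\le\epsilon n$, and every connected set of at most $k$ vertices avoiding $X$ has nonnegative cost.
\end{lemma}

\begin{proof}
Partition the connected sets of at most $k$ vertices into a bounded number of classes, so that two sets in one class are disjoint and have no edge between them. Start with independent uniform signs. A \emph{sweep} runs through the classes in order and reverses each set of the current class that has negative cost.

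There are at most $\Delta n/2$ reversals in total. So one of the first $J$ sweeps makes at most $\Delta n/(2J)$ of them. Take the signing at the start of that sweep, and let $X$ consist of the vertices reversed during it and their neighbours. For a large constant $J$ we have $|X|\le\epsilon n$. A connected set of at most $k$ vertices avoiding $X$ keeps its cost throughout the sweep and is not reversed, so this cost is nonnegative.

During the first $J$ sweeps, each sign is an odd function of the initial signs within a bounded distance. The sum of the signs at the start of each sweep thus has mean zero and variance $O(n)$. By Chebyshev's inequality, all $J$ sums have absolute value at most $\epsilon n$ with probability $1-o(1)$.
\end{proof}

\begin{proposition}\label{prop:bounded}
If $nq\le C$ for a constant $C$, then for either $\kappa$, a.a.s.\ $G_{n,q}$ has a stable balanced signing.
\end{proposition}

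\begin{proof}
Choose $0<\delta\le e^{-C}/10$ so that Lemma~\ref{lem:sparse}(1), with $\epsilon=1/20$, covers all sets of at most $\delta n$ vertices. The number of edges and the numbers of vertices of each fixed degree are concentrated. Hence a.a.s.\ there are at least $5\delta n$ isolated vertices. Likewise, for a large constant $\Delta$, a.a.s.\ at most $\delta n/20$ edges meet vertices of degree greater than $\Delta$.

Set the isolated vertices aside, and then delete these edges to obtain a graph $G'$. Apply Lemma~\ref{lem:sweeps} to $G'$ with $k=20(\Delta+1)$ and $\epsilon=\delta/(20\Delta)$. We claim that the resulting signing satisfies, in $G$,
\begin{equation}\label{eq:barrier}
 \cost(T)\ge-|T|/5-\delta n/10\qquad(T\subseteq V(G'),\ |T|\le\delta n).
\end{equation}

Split $G'[T\setminus X]$ into connected pieces as follows. A component with fewer than twenty vertices is one piece. In any other component, root a spanning tree, repeatedly cut off a minimal descendant subtree with at least twenty vertices, and attach the remainder to the last piece. These pieces have between twenty and $k$ vertices.

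If the larger components have $t$ vertices in total, they span at most $21t/20$ edges, and at least $19t/20$ of these lie inside pieces. So at most $|T|/10$ edges join different pieces. Every piece has nonnegative cost in $G'$, and therefore $T\setminus X$ has cost at least $-|T|/5$ in $G'$. The vertices of $T\cap X$ and the deleted edges each change the cost by at most $\delta n/20$. This proves \eqref{eq:barrier}.

Now repeatedly reverse a vertex of negative margin in $G$. Each step lowers the number of edges with $\kappa\sigma_u\sigma_v=-1$ by at least one. So the set $T$ of vertices whose signs differ from their starting values always has $\cost(T)\le-|T|$. By \eqref{eq:barrier}, its size never reaches $\lfloor\delta n\rfloor$. The process ends with a stable signing of the non-isolated vertices whose sum has absolute value at most $3\delta n$. Choose the signs of the isolated vertices to make the total zero or one.
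\end{proof}

\section{The random graph process}\label{sec:process}

Our results concern one density at a time. We expect a corresponding statement for all densities at once, which we have not proved.

\begin{conjecture}
Let $n$ be even, and delete the edges of $K_n$ in a uniformly random order. A.a.s.\ every graph in this process has an external bisection, and every graph in it of maximum degree less than $n-1$ has an internal bisection.
\end{conjecture}

The selection argument gives no efficient procedure for finding the bisections. The algorithmic question in \cite[Section~1.2]{ACKK} is not answered here.

\appendix
\section{The overlap exponent}\label{app:overlap}

We prove Lemma~\ref{lem:overlap}. We first take $f$ to be the indicator of $[0,\infty)$, and then pass to finite parameters.

\subsection{The half-line}

For the indicator we have $\alpha=\sqrt{2/\pi}$ and $\Phi=1/(2\pi)>1/7$. The function $\Psi$ is even, so let $0<\rho<1$. Define $s,z,t$ by
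\[
 \rho=\sin(\pi s/2)\quad(0<s<1),\qquad z=1-s^2,\qquad \rho=s+tz .
\]
Integration over a quadrant gives
\[
 I_{\pm\rho}=\frac{1\pm s}4,\qquad
 \frac{\mu_\rho}\alpha=\frac{1+\rho}{1+s}=1+t(1-s),\qquad
 \frac{\mu_{-\rho}}\alpha=\frac{1-\rho}{1-s}=1-t(1+s).
\]
The first two terms of \eqref{eq:Psi} are
\[
 a\log\frac{1+s}{2a}+b\log\frac{1-s}{2b}\le0,
\]
by concavity of the logarithm. For the other terms,
\[
 \mu_\rho^2+\mu_{-\rho}^2=\alpha^2\{2-4st+2t^2(2-z)\},\qquad
 a\mu_\rho+b\mu_{-\rho}=\alpha^2(1+t^2z).
\]
Substituting these expressions and writing $t=\theta s$, we obtain
\begin{equation}\label{eq:Psi-bound}
 \Psi(\rho)\le\frac{s^2}\pi\left\{(2\theta-1)^2-\theta z(6\theta-2-\theta z)\right\}.
\end{equation}

The polynomial $s(3-s^2)/2=s+sz/2$ is the Hermite interpolant of $\sin(\pi s/2)$ at the nodes $-1,-1,0,1,1$. The remainder formula gives, for some $\xi\in(-1,1)$,
\[
 \rho-s-\frac{sz}2=\frac{(\pi/2)^5\cos(\pi\xi/2)}{120}\,sz^2 .
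\]
Since $(\pi/2)^5<10$, it follows that $1/2\le\theta\le1/2+z/12$. Therefore
\[
 (2\theta-1)^2\le z/36,\qquad \theta(6\theta-2-\theta z)\ge\theta(5\theta-2)\ge1/4 .
\]
By \eqref{eq:Psi-bound},
\[
 \Psi(\rho)\le-\frac2{9\pi}s^2(1-s^2).
\]
As $s\ge2\rho/\pi$, the ratio $\Psi(\rho)/\rho^2$ is bounded above by a negative constant on $0<|\rho|\le0.99$.

\subsection{Finite parameters}

As $g\to0$ and $\lambda\to\infty$, the function $f$ converges boundedly to the indicator at every nonzero point. For $|\rho|\le0.99$, the bivariate normal density and its first two derivatives in $\rho$ are dominated by a common function with Gaussian decay. Hence $\alpha$ and $\Phi$ converge to the values above. Also $\Psi$ and its first two derivatives converge uniformly on $[-0.99,0.99]$.

For every choice of the parameters, $\Psi$ is even and $\mu_0=\alpha$. Thus $\Psi(0)=\Psi'(0)=0$, and
\[
 \frac{\Psi(\rho)}{\rho^2}=\int_0^1(1-x)\Psi''(x\rho)\,dx .
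\]
This ratio therefore converges uniformly as well. All the bounds of Lemma~\ref{lem:overlap} follow for a sufficiently small $g$ and all sufficiently large $\lambda$.\qed

\section*{AI disclosure}
This paper was written by an AI system. No step of the proofs relies on a computer calculation.

\end{document}
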